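\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\define}[1]{{\bfseries\itshape #1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sine}{\mathrm{Sine}_1}

\begin{document}

\title{\bfseries Quantum Star Graphs:\\ Strong Backscattering and Universal Spectral Statistics\\ up to Tanner's Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large quantum graphs are expected to have the spectral statistics of random matrices if their classical dynamics relaxes fast enough. For $B$ bonds and a classical gap $\Delta_g\sim B^{-\alpha}$, the supersymmetry method supports this when $\alpha<1/2$, while Tanner conjectured the range $\alpha<1$. We prove a sufficient condition for time-reversal invariant star graphs with a fixed central scattering matrix. It involves only the classical Green function and allows for almost total backscattering. It yields all correlation functions and the level spacing distribution of the Gaussian orthogonal ensemble. If the probability to leave a bond is spread evenly over the other bonds, the condition holds for every $\alpha<1$, even when all decaying classical modes are soft. We also show that this exponent cannot be improved.
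\end{abstract}

\section{Introduction}

According to Bohigas, Giannoni and Schmit \cite{BGS}, the levels of a classically chaotic quantum system fluctuate like the eigenvalues of a large random matrix. Kottos and Smilansky \cite{KS} proposed quantum graphs as a testing ground for this conjecture. On a graph the classical dynamics is a finite Markov chain, and one may ask how fast this chain has to relax.

Tanner \cite{Tanner} conjectured that its gap may close like $B^{-\alpha}$ for any $\alpha<1$, where $B$ is the number of bonds. Gnutzmann and Altland \cite{GA} obtained the universal two-point function from a supersymmetric $\sigma$-model. Their argument is presented for star graphs in the review of Gnutzmann and Smilansky \cite{GS}, where $\alpha<1/2$ is required whenever the number of soft classical modes is extensive. Pluha\v{r} and Weidenm\"uller \cite{PW} treated higher correlation functions. These derivations neglect the massive modes on the basis of a Gaussian approximation, and a recent survey \cite{BG} describes them as falling short of mathematical proof. The Neumann star graph, which has $\alpha=1$, is known not to be universal \cite{BK}. Maltsev and Osman \cite{MO} have proved the random-matrix variance on mesoscopic scales for two ensembles of random quantum graphs.

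Related models have seen rapid progress. Bourgade and Huang \cite{BH} characterised the sine processes by their loop equations. Local universality has been established for random regular graphs \cite{HHW}, and for the weakly disordered Anderson model on such graphs \cite{OAI1} and on tori \cite{YY}. A star graph with strong backscattering belongs to the opposite regime, in which the disorder is much stronger than the hopping. For \emph{random} hopping this is the Rosenzweig--Porter model, which is well understood \cite{LSY,CEH}. On a graph, however, the hopping is deterministic.

The purpose of this paper is to prove universality for individual star graphs under a classical condition which covers this regime and reaches Tanner's exponent. We close the bonds one by one and follow the scattering matrix of those that remain. The limit is identified by its symmetries, without loop equations or Dyson's Brownian motion.

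Several ingredients have earlier sources. The matrix martingale in Section \ref{sec:classical} is modelled on the approximate Gaussian elimination of Kyng and Sachdeva \cite{KyS}. Closest to the rest of that section is \cite{OAI2}, as explained in \cite[Section 1.2.2]{YY}, where the fourth moment of a row of the resolvent is controlled through the inverse of a classical Laplacian. Closing a bond is the projection between unitary groups studied in \cite{Neretin,BNN}, and our treatment of backscattering rests on the Poisson kernel \cite{MPS}. The link between corners of Cayley transforms and the sine process goes back to \cite{BO}. The idea to detect Gaussian projections through inner products is from \cite{DF}.

The paper is organised as follows. Section \ref{sec:conditions} states the conditions for universality. Section \ref{sec:closing} introduces reduced graphs, and Section \ref{sec:classical} controls their classical dynamics. Universality is proved for a special class of flat graphs in Section \ref{sec:flat}, and the general case is reduced to this class in Section \ref{sec:reduction}. Section \ref{sec:higher} treats correlation functions and the failure of universality. Appendix \ref{app} lists the results that we quote.

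\subsection{Star graphs and their classical evolution}

A \define{star graph} consists of $B$ bonds with lengths $L_x$ and a unitary $B\times B$ \define{star scattering matrix} $S$ which does not depend on the wave number. Its spectrum $\{k_n\}$ is the set of zeros of $\det(1-e^{2ikL}S)$, where $L=\operatorname{diag}(L_x)$. We assume throughout that $S=S^T$, that the lengths are rationally independent, and that
\[
w_x\equiv L_x\Big/\sum_yL_y\le C/B .
\]
Here and below $C$ denotes constants which do not depend on the size of the graph. We write $^*$ for complex conjugation and $^\dagger$ for the adjoint.

The \define{classical map} $\M_{xy}=|S_{xy}|^2$ is symmetric and bistochastic, and we assume that it is irreducible. The \define{transmission} of a bond is $t_x=1-\M_{xx}$. A particle which leaves $x$ jumps to $y\ne x$ with probability $\pi^x_y=\M_{xy}/t_x$, and we set $\pi^x_x=0$. Let $\Pi$ be the projector on constant vectors. The \define{spectral gap} $\Delta_g$ is the smallest non-zero eigenvalue of $1-\M$. The \define{classical Green function} $\Gamma$ is the inverse of $1-\M$ on the range of $1-\Pi$, with $\Gamma\Pi=0$.

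\section{Spectral statistics and conditions for universality}
\label{sec:conditions}

\subsection{Spectral averages}

The mean level spacing is $\overline\Delta=\pi/\sum_xL_x$. Consider the points $(k_n-k)/\overline\Delta$, where $k$ is uniform in $[0,K]$. The phases $e^{2ikL_x}$ cover the torus ergodically. Hence, as $K\to\infty$, these points converge in law to the stationary point process
\begin{equation}
\Xi=\{s:\ \det(1-e^{2\pi isw}ZS)=0\},
\label{eq:Xi}
\end{equation}
where $w=\operatorname{diag}(w_x)$ and $Z=\operatorname{diag}(z_x)$ has independent uniform phases $z_x=e^{i\phi_x}$. We only use the description \eqref{eq:Xi}. Setting $w_x=1/B$ in it gives the eigenphase statistics considered in \cite{GS}, which is therefore covered as well.

A sequence of graphs with $B\to\infty$ is \define{universal} if $\Xi$ converges in law to $\Sine$, the bulk limit of the Gaussian and circular orthogonal ensembles (GOE and COE) at unit density.

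\subsection{The Green function condition and the gap condition}

Our condition concerns the quantity
\begin{equation}
\varepsilon=\max_{x,y}\Big|\Gamma_{xy}-\frac{\delta_{xy}}{t_x}\Big| .
\end{equation}
If the $\M_{xy}$ are read as conductances, the resistance between two bonds is $1/t_x+1/t_y+O(\varepsilon)$, a form familiar from \cite{LRH}. The contact resistances $1/t_x$ may be very large. Only the remainder has to be small.

\begin{theorem}\label{thm:main}
A sequence of star graphs with $\varepsilon\le(\ln B)^{-300}$ is universal. Its correlation functions of all orders, integrated against continuous functions of compact support, and its level spacing distribution converge to those of the GOE.
\end{theorem}

To relate $\varepsilon$ to the gap, write $1-\M=\operatorname{diag}(t_x)-\M^\circ$, where $\M^\circ$ is the off-diagonal part. Using $(1-\M)\Gamma=1-\Pi$ once from each side gives
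\begin{equation}
\Gamma_{xy}-\frac{\delta_{xy}}{t_x}=\frac{\M^\circ_{xy}}{t_xt_y}-\frac1{Bt_x}-\frac1{Bt_y}+\langle\pi^x,\Gamma\pi^y\rangle .
\label{eq:Gamma}
\end{equation}
Let $q=\max_{x,y}\pi^x_y\ge1/(B-1)$ be the largest jump probability. We have $t_x\ge(1-1/B)\Delta_g$, $\|\pi^x\|^2\le q$ and $\|\Gamma\|=1/\Delta_g$. Thus $\varepsilon\le5q/\Delta_g$.

\begin{corollary}\label{cor:gap}
The conclusions of Theorem \ref{thm:main} hold if $\Delta_g\ge5q(\ln B)^{300}$. In particular, if $q\le C/B$ they hold for $B\Delta_g\ge(\ln B)^{301}$, and so for $\Delta_g\sim B^{-\alpha}$ with any $\alpha<1$.
\end{corollary}

In the other direction we have the following.

\begin{theorem}\label{thm:converse}
If the bonds with $t_x\le Cw_x$ carry a fraction of the total length which is bounded away from zero, the sequence is not universal.
\end{theorem}

As an example, let $H=H^T=H^{-1}$ have entries $\pm B^{-1/2}$. Such Hadamard matrices exist whenever $B$ is a power of two. Put
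\begin{equation}
S=\cos\theta\;1+i\sin\theta\;H,\qquad\text{so that}\qquad\M=\cos^2\theta\;1+\sin^2\theta\;\Pi .
\end{equation}
Here $q=1/(B-1)$, and all $B-1$ decaying modes have the mass $\Delta_g=\sin^2\theta$. These graphs are universal if $B\Delta_g\ge(\ln B)^{301}$. They are not universal if $B\Delta_g$ is bounded, because the bonds with $w_x\ge1/(2B)$ carry at least half of the length. The exponent in Corollary \ref{cor:gap} is therefore optimal.

For $1/2<\alpha<1$ the Gaussian estimate $B^{2\alpha-1}$ of the massive modes in \cite{GS} diverges in this example, although the true correction tends to zero.

\section{Opening and closing bonds}
\label{sec:closing}

\subsection{Reduced graphs}

We regard each bond as a lead with an incoming amplitude $a_x$ and an outgoing amplitude $b_x$, where $b=Sa$. Fix a bond $j$ and put $r=S_{jj}$. \define{Closing} $j$ with the phase $z$ imposes $a_j=zb_j$ and removes the index $j$. Inserting a \define{barrier} with parameter $|d|<1$ replaces $a_j$ and $b_j$ by
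\[
\frac{a_j-db_j}{\sqrt{1-|d|^2}}\qquad\text{and}\qquad\frac{b_j-d^*a_j}{\sqrt{1-|d|^2}} .
\]
Both operations conserve flux, so the new matrix $S'$ is unitary. Operations on different bonds commute. With $d=z$ in the case of closing, both give
\begin{equation}
S'_{xy}=S_{xy}+c\,S_{xj}S_{jy}\quad(x,y\ne j),\qquad c=\frac d{1-dr},\qquad|c|\le\frac2{t_j}.
\label{eq:step}
\end{equation}
For a barrier one has in addition
\begin{equation}
S'_{xj}=S'_{jx}=\frac{\sqrt{1-|d|^2}}{1-dr}\,S_{xj},\qquad S'_{jj}=\frac{r-d^*}{1-dr}.
\label{eq:barrier}
\end{equation}
Thus $S'$ is symmetric. If we set $t_j'=0$ for a closed bond, then in both cases
\begin{equation}
1+2\re(cr)-|c|^2t_j=\frac{1-|d|^2}{|1-dr|^2}=\frac{t'_j}{t_j}.
\label{eq:flux}
\end{equation}
For a uniform phase $z$ one has $\EE c=\EE c^2=0$ and $\EE|c|^2=1/t_j$.

Closing with $z$ is the same as inserting a barrier and then closing with $\hat z=(z-d)/(1-d^*z)$. We \define{match} the bond $x$ by choosing $d=S_{xx}^*$, where $S$ is always the original matrix. The phase of $\hat z_x$ then has the derivative
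\begin{equation}
P_x(\phi_x)=\frac{t_x}{|1-S_{xx}e^{i\phi_x}|^2},\qquad\text{with}\qquad P_x\le\frac4{t_x},\quad|(\ln P_x)'|\le\frac4{t_x}.
\label{eq:Poisson}
\end{equation}
In particular, $\hat z_x$ is uniform if $\phi_x$ has the density $P_x/2\pi$.

The \define{reduced matrix} $S^A$ is obtained by closing all bonds $x\notin A$ with the phases $z_x$. It does not depend on the phases in $A$.

\subsection{The Cayley transform}

Take the square roots $z_x^{1/2}$ uniform on the circle, and put $U=Z^{1/2}SZ^{1/2}$ and $U^A=Z_A^{1/2}S^AZ_A^{1/2}$. Almost surely $1-U$ is invertible, and the \define{Cayley transform}
\[
G=i(1+U)(1-U)^{-1}
\]
is real symmetric. By Schur's formula, the corner $G_{AA}$ is the Cayley transform of $U^A$.

For a set $I$ with complement $c$ we define
\begin{equation}
\Psi=G_{\cdot I}(G_{II}+i)^{-1},\qquad G=F+\Psi G_{II}\Psi^\dagger ,
\label{eq:decomp}
\end{equation}
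and denote the rows of $\Psi$ by $\Psi_k$. Schur's formula for $(1-U)^{-1}=\frac12(1-iG)$ gives
\begin{equation}
\Psi_c=(1-U_{cc})^{-1}U_{cI},\qquad G^I\equiv i(1+U_{cc})(1-U_{cc})^{-1}=F_{cc}+i\Psi_c\Psi_c^\dagger ,
\label{eq:open}
\end{equation}
where $F$ and $\Psi\Psi^\dagger$ are real. By the same formula, the corner of $G^I$ on a set $K$ is the Cayley transform of the corner of $U^{I\cup K}$ on $K$. If $K$ has bounded size and the entries of $S^{I\cup K}$ are at most $\Lambda=o(1)$, it follows that
\begin{equation}
G^I_{kl}=i\delta_{kl}+2iU^{I\cup K}_{kl}+O(\Lambda^2)\qquad(k,l\in K).
\label{eq:expand}
\end{equation}
Suppose that this holds for all pairs $K$ outside $I$. Since $F_{Il}=(G_{II}+i)^{-1}\Psi_l^\dagger$, we obtain
\begin{equation}
\|\Psi_k\|^2\le2,\quad|F_{kl}|\le2\quad\text{for all }k,l,\qquad|F_{kl}|\le C\Lambda\quad\text{for }k,l\notin I .
\label{eq:Fsmall}
\end{equation}
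Moreover, if the phases in $I$ are uniform and independent of $S^I$, the eigenphases of $U^I$ have a constant density. Therefore
\begin{equation}
\|G_{II}\|\le\lambda|I|\qquad\text{with probability }1-O(1/\lambda).
\label{eq:Wegner}
\end{equation}

To compare Hermitian matrices of different sizes, list the positive eigenvalues and the negative ones separately by decreasing modulus, and pad both lists with zeros. Let $\dist$ be the supremum distance between such lists. By Weyl's inequality it is bounded by the norm distance. A sequence of random matrices \define{has the universal limit} if the finite-dimensional distributions of its lists converge to those formed from the numbers $1/(\pi s)$, $s\in\Sine$. An eigenphase $\vartheta$ of $U$ gives the eigenvalue $-\cot(\vartheta/2)$ of $G$. Hence the Cayley transform of a $\nu\times\nu$ COE matrix, divided by $\nu$, has the universal limit.

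\section{Classical evolution on reduced graphs}
\label{sec:classical}

For real vectors $f$ and $u$ with $\sum_xu_x=0$ we introduce the \define{energy} and the \define{resistance}
\[
\En(f)=\tfrac12\sum_{x,y}\M_{xy}(f_x-f_y)^2,\qquad\R(u)=\langle u,\Gamma u\rangle=\max_f\,[2\langle u,f\rangle-\En(f)],
\]
and write $\|u\|_t^2=\sum_xu_x^2/t_x$. For $\rho\le1$ we call $S$ \define{$(\epsilon,\rho)$-regular} if
\begin{align}
\M_{xy}&\le\epsilon\,t_xt_y\qquad(x\ne y),\label{eq:R1}\\
\big|\R(u)-\|u\|_t^2\big|&\le\rho\|u\|_t^2+\epsilon\|u\|_1^2 .\label{eq:R2}
\end{align}
Every star graph is $(4\varepsilon,0)$-regular. Indeed, \eqref{eq:R2} is immediate, and the rows of $\Gamma$ sum to zero, so that
\begin{equation}
1/t_x\le B\varepsilon .
\label{eq:tmin}
\end{equation}
Together with $\langle\pi^x,\Gamma\pi^y\rangle\ge-\varepsilon$, equation \eqref{eq:Gamma} now gives \eqref{eq:R1}.

Let $p$ be a probability vector with $p_x\le\epsilon't_x$, and let $u_x=p_x(f_x-\langle p,f\rangle)$. Then $\langle u,f\rangle$ is the variance of $f$ under $p$. From $\langle u,f\rangle^2\le\R(u)\En(f)$ and \eqref{eq:R2} we get
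\begin{equation}
\operatorname{Var}_pf\le(2\epsilon'+\epsilon)\,\En(f).
\label{eq:var}
\end{equation}

\subsection{A single step}

Fix $j$, write $\tilde f_x=f_x-\langle\pi^j,f\rangle$, and put
\[
v_j(f)=\sum_{x\ne j}\M_{xj}\tilde f_x^2=t_j\operatorname{Var}_{\pi^j}f,\qquad
h_j(f,g)=\sum_{x,y\ne j}\tilde f_xS_{xj}S^*_{xy}S_{yj}\tilde g_y .
\]
A corner of $S^*$ is a contraction, so $|h_j(f,g)|^2\le v_j(f)v_j(g)$.

\begin{lemma}\label{lem:step}
Closing $j$, or inserting a barrier on $j$, changes the energy to
\[
\En'(f)=\En(f)+(t_j'-t_j)\tilde f_j^2-2\re\,[c\,h_j(f,f)] .
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:step} into the terms with $x,y\ne j$, and use $\sum_{x\ne j}\M_{xj}\tilde f_x=0$ and $\sum_{y\ne j}S^*_{xy}S_{yj}=-rS_{xj}^*$. These terms change by
\[
\big(|c|^2t_j-2\re(cr)\big)v_j-2\re(ch_j)=(1-t_j'/t_j)\,v_j-2\re(ch_j),
\]
where we used \eqref{eq:flux}. The remaining terms add up to $v_j+t_j\tilde f_j^2$, and they are multiplied by $t_j'/t_j$.
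\end{proof}

Note that $\En(f)-t_j\tilde f_j^2$ is the minimum of $\En$ over $f_j$. On average, closing a bond therefore eliminates one node from the electrical network exactly, however strong the backscattering is.

\subsection{Matching a few bonds}

\begin{lemma}\label{lem:match}
Let $S$ be $(\epsilon,0)$-regular, and let $n^2\epsilon\to0$. After matching $n$ bonds the matrix is $(Cn\epsilon,Cn^2\epsilon)$-regular, and its diagonal entries on these bonds are $O(n\epsilon)$.
\end{lemma}

\begin{proof}
We match the bonds one at a time. As long as \eqref{eq:R1} holds with $2\epsilon$, a step at $j$ changes $S_{xy}$ by at most $4\epsilon\sqrt{t_xt_y}$ for $x,y\ne j$, including $x=y$. It thus multiplies $t_x$ by $1+O(\epsilon)$, and it leaves $\M_{xj}/t_j$ unchanged. Since $n\sqrt\epsilon\to0$, \eqref{eq:R1} holds with $2\epsilon$ throughout. When $j$ is matched, $S_{jj}$ has moved by $O(n\epsilon t_j)$ from its original value. Then $S_{jj}'=O(n\epsilon)$ by \eqref{eq:barrier}, and later steps preserve this bound.

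Assume inductively that the coefficient of $\|u\|_1^2$ in \eqref{eq:R2} is $O(n\epsilon)$. By \eqref{eq:var}, the last term in Lemma \ref{lem:step} is then $O(n\epsilon)\min_{f_j}\En$. Let $u^\flat=u+u_j(\pi^j-e_j)$, so that $\langle u,f\rangle=\langle u^\flat,f\rangle+u_j\tilde f_j$. Maximising separately over $\tilde f_j$ and the other variables gives
\[
\R'(u)=(1+O(n\epsilon))\,\R(u^\flat)+u_j^2/t_j' .
\]
We have $\|u^\flat\|_1\le\|u\|_1$ and $\|u^\flat\|_t^2=\sum_{x\ne j}u_x^2/t_x+O(\epsilon\|u\|_1^2)$. So each step raises $\rho$ by $O(n\epsilon)$, and it raises the coefficient of $\|u\|_1^2$ by $O(\epsilon)+O(n^2\epsilon^2)$. This closes the induction.
\end{proof}

\subsection{Closing all other bonds}

For matrices of size at most $N$ we put $\ell=\ln N$. An event holds with \define{overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$. We use Freedman's inequality in the form \eqref{eq:Freedman}.

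\begin{proposition}\label{prop:close}
Let $A$ be a set of $m\ge\ell^{20}$ bonds on which $|S_{xx}|^2\le1/m$. Let $S$ be $(\epsilon,\rho)$-regular with $\epsilon\le m^{-3/2}$ and $\rho\le m^{-1/2}$. If the other bonds are closed with independent uniform phases, then with overwhelming probability, uniformly in $S$ and $A$,
\begin{equation}
\max_{x,y}|S^A_{xy}|^2\le\ell^7/m,\qquad\|\M^A-\Pi\|\le\ell^6/\sqrt m .
\label{eq:reduced}
\end{equation}
\end{proposition}

\begin{proof}
Put $\delta=1/m$. We close the bonds in a uniformly random order. Let $V_i$ be the set which remains after $i$ steps, and let $n_i=|V_i\setminus A|$, so that $\sum_i1/n_i\le2\ell$. Current quantities carry the label $(i)$, while $t_x$, $\En$ and $\R$ refer to the initial matrix. Define
\[
\sigma_{xy}=\frac{S^{(i)}_{xy}}{\sqrt{t_xt_y}},\qquad Y_y=\sum_{x\in V_i\setminus\{y\}}t_x|\sigma_{xy}|^4 .
\]
Let $\widetilde\En_i$ be $\En^{(i)}$ plus the terms $t_j\tilde f_j^2$ of all closed bonds $j$, each formed with the matrix at the time of its closing. Minimising $\widetilde\En_i$ over the closed bonds returns $\En^{(i)}$.

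We claim that at all times, and for all $x,y\in V_i$,
\[
\text{(a)}\ \ |\sigma_{xy}-\sigma^{(0)}_{xy}|\le\ell^3\sqrt\delta,\qquad
\text{(b)}\ \ |\widetilde\En_i-\En|\le\ell^5\sqrt\delta\;\En,\qquad
\text{(c)}\ \ Y_y\le\ell^2\delta .
\]
These bounds hold initially, since $Y_y\le\epsilon$. We stop the process as soon as one of them fails, and we freeze any quantity once one of its indices is closed. It suffices to prove the bounds for the stopped process.

Before each step we then have $|\sigma_{xy}|\le\Lambda\equiv2\ell^3\sqrt\delta$ for $x\ne y$, and $t^{(i)}_x=t_x(1+O(\Lambda))$. Closing $j$ adds $\gamma\sigma_{xj}\sigma_{jy}$ to $\sigma_{xy}$, where $\gamma=ct_j$. Given $j$,
\[
|\gamma|\le3,\qquad\EE\gamma=0,\qquad\EE|\gamma|^2\le2t_j .
\]

\emph{Bound (a).} The entry $\sigma_{xy}$ is a martingale with increments at most $3\Lambda^2$. By the Cauchy--Schwarz inequality its conditional variances are at most $2\sqrt{Y_xY_y}/n_i$. It therefore moves by $O(\ell^{5/2}\sqrt\delta+\ell^2\Lambda^2)=o(\ell^3\sqrt\delta)$.

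\emph{Bound (b).} By Lemma \ref{lem:step}, $\widetilde\En_i$ is a martingale with increments $X=-2\re(ch_j)$. We regard $X$ as a symmetric operator on vectors modulo constants, with the inner product $\En$. Applying \eqref{eq:var} to the initial matrix and the current $\pi^j$ gives $v_j\le C\Lambda^2t_j^{(i)}\En$. Hence
\[
\|X\|\le C\Lambda^2,\qquad\En(Xf)\le C\Lambda^2|c|^2t_j^{(i)}v_j(f).
\]
Now $\EE|c|^2t_j^{(i)}=1$ and $\sum_jv_j\le2\En^{(i)}\le2\widetilde\En_i\le4\En$. The conditional mean of $X^2$ is thus at most $C\Lambda^2/n_i$. The martingale moves by $O(\ell^{3/2}\Lambda+\ell^2\Lambda^2)=o(\ell^5\sqrt\delta)$.

\emph{Bound (c).} We use $|a+b|^4\le|a|^4+4|a|^2\re(a^*b)+8|a|^2|b|^2+3|b|^4$. The increment of $Y_y$ on closing $j\ne y$ is at most
\[
D=4\re(\gamma\kappa_j)+8|\gamma|^2\beta_j+3|\gamma|^4|\sigma_{jy}|^4Y_j,
\]
where, with sums over $x\ne j,y$,
\[
\kappa_j=\sigma_{jy}\sum_xt_x|\sigma_{xy}|^2\sigma_{xy}^*\sigma_{xj},\qquad
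\beta_j=|\sigma_{jy}|^2\sum_xt_x|\sigma_{xy}|^2|\sigma_{xj}|^2 .
\]
The main point is the mean of the second term. Put $f_x=|\sigma_{xy}|^2$ for $x\in V_i\setminus\{y\}$ and $f_y=0$. Then
\[
\sum_jt_j\beta_j=\langle f,\M^{(i)\circ}f\rangle\equiv\Sigma,\qquad\En^{(i)}(f)=(1+O(\Lambda))Y_y-\Sigma .
\]
Let $\tau=\sum_{x\in V_i}t_x\ge m/2$ and $\chi=\sum_xt_xf_x\le2$. The vector $u_x=t_x(f_x-\chi/\tau)$ on $V_i$ has zero sum, $\|u\|_1\le4$, and $\|u\|_t^2=\langle u,f\rangle=Y_y-\chi^2/\tau$. By (b) and \eqref{eq:R2},
\[
2\langle u,f\rangle-\En^{(i)}(f)\le\R^{(i)}(u)\le(1+C\ell^5\sqrt\delta)\,Y_y+C\epsilon .
\]
The leading terms $Y_y$ cancel, and we are left with $\Sigma\le C(\delta+\ell^5\sqrt\delta\,Y_y)\le C\delta$. The third term of $D$ has conditional mean at most $C\ell^4\delta^2/n_i$. So $D$ has conditional mean at most $C\delta/n_i$.

For the fluctuations, note that $\sum_{x\ne y}t_x|\sigma_{xy}|^3\le\sqrt{2Y_y}$, whence $|D|\le C\Lambda^2\ell\sqrt\delta$. The off-diagonal part of $S^{(i)}$ has norm at most $2$, so
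\[
\sum_jt_j|\kappa_j|^2\le4\Lambda^2\sum_{x\ne y}t_x|\sigma_{xy}|^6\le4\Lambda^4Y_y .
\]
The other two terms of $D$ lie between $0$ and $C\Lambda^2\ell^2\delta$, and we have bounded their means. The conditional second moment of $D$ is therefore at most $C\Lambda^4\ell^2\delta/n_i$. Altogether
\[
Y_y\le\epsilon+C\ell\delta+C\ell^3\Lambda^2\sqrt\delta=o(\ell^2\delta).
\]

A union bound over the indices proves the claim. The first part of \eqref{eq:reduced} follows from (a). For $u$ supported in $A$ we have $\epsilon\|u\|_1^2\le\sqrt\delta\,\|u\|^2$. So (b) and \eqref{eq:R2} give $\R^A(u)=(1+O(\ell^5\sqrt\delta))\|u\|^2$, which implies the second part.
\end{proof}

\section{Flat graphs and universality}
\label{sec:flat}

A symmetric unitary $n\times n$ matrix is \define{flat} if $\max|S_{xy}|\le n^{-1/3}$ and $\|\M-\Pi\|\le n^{-1/3}$.

\begin{proposition}\label{prop:flat}
For any sequence of flat matrices with $n\to\infty$, the matrix $G/n$ has the universal limit.
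\end{proposition}

We will show that small corners of $G$ become invariant under orthogonal conjugation. In this section
\[
\ell=\ln n,\qquad m=\lceil\ell^{20}\rceil,\qquad M=\lceil e^{\sqrt\ell}\rceil .
\]
Every power of $M$ is thus $o(n)$, and every power of $\ell$ is $o(M)$. We write $X\prec Y$ or $X=O_\prec(Y)$ for $|X|\le\ell^CY$, where $C$ may depend on the fixed order of a moment.

A flat matrix is $(2n^{-2/3},Cn^{-1/3})$-regular, so \eqref{eq:reduced} applies to every set $A$ with $m\le|A|\le M^2$. Expectations are restricted to events of overwhelming probability on which the bounds in use hold. The integrands are then at most polynomially large, and the choice of event is immaterial.

\subsection{Moments of the reduced amplitudes}

Let $A$ be a uniformly random set of size $\nu$, and let $x\ne y$ be uniform in $A$. Put $e_p(\nu)=\EE|S^A_{xy}|^{2p}$, and close one more random bond $j\ne x,y$. In the expansion of \eqref{eq:step} the phase average leaves
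\[
e_p(\nu-1)=e_p(\nu)+\frac{p^2}{\nu}\,\EE\big[|S^A_{xy}|^{2p-2}\big((\M^A)^2\big)_{xy}\big]+O_\prec(\nu^{-p-3/2}).
\]
By \eqref{eq:reduced},
\[
\|(\M^A)^2-\Pi\|_{\rm HS}\le\|\M^A-\Pi\|\,\|\M^A\|_{\rm HS}\prec\nu^{-1/2}.
\]
The mean of $|((\M^A)^2)_{xy}-1/\nu|$ over $x,y$ is therefore $O_\prec(\nu^{-3/2})$. Hence
\[
e_p(\nu-1)=e_p(\nu)+p^2\nu^{-2}e_{p-1}(\nu)+O_\prec(\nu^{-p-3/2}).
\]
We sum this from $\nu=M^2$, where $e_p\prec\nu^{-p}$, and use induction on $p$ with $e_0=1$. The result is
\begin{equation}
e_p(\nu)=p!\,\nu^{-p}\big(1+O_\prec(\nu^{-1/2}+\nu/M^2)\big)\qquad(M\le\nu\le M^2).
\label{eq:ep}
\end{equation}

\subsection{Gaussian scattering states}

Let $J$ be a uniformly random set of $M$ bonds. We call the phases in $J$ \define{inner} and the others \define{outer}. By \eqref{eq:open}, the real matrix $H=\im G^J$ is non-negative, has rank at most $M$, and depends only on $J$ and the outer phases. Write $H_{kl}=\langle a_k,a_l\rangle$ with $a_k\in\mathbb R^M$.

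Let $\EE_k$ denote the uniform average over $k\notin J$. Put $Q=\EE_k\,a_ka_k^T$, and let $g$ be a centred Gaussian vector with covariance $Q$. The deviation from Gaussian moments is the tensor
\[
T_p=\EE_k\,a_k^{\otimes2p}-\EE_g\,g^{\otimes2p}.
\]

\begin{lemma}\label{lem:tensor}
$\EE\|T_p\|^2\prec M^{-p-1/2}$.
\end{lemma}

\begin{proof}
For $k\ne l$, \eqref{eq:expand} gives $H_{kl}=2\re U^{J\cup\{k,l\}}_{kl}+O_\prec(1/M)$, and the phase of this entry of $U^{J\cup\{k,l\}}$ is uniform. Coinciding indices have probability $O(1/n)$. So \eqref{eq:ep} yields
\begin{equation}
\EE\,\EE_{k,l}H_{kl}^{2p}=(2p-1)!!\,(2/M)^p+O_\prec(M^{-p-1/2}).
\label{eq:H}
\end{equation}
Next, $\tr Q^4$ is the average of $H_{k_1k_2}H_{k_2k_3}H_{k_3k_4}H_{k_4k_1}$. Use \eqref{eq:expand} with $A=J\cup\{k_1,\dots,k_4\}$ and average over the four phases. Up to $O_\prec(M^{-5/2})$, only
\[
2\re\,S^A_{k_1k_2}S^{A*}_{k_2k_3}S^A_{k_3k_4}S^{A*}_{k_4k_1}
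\]
remains. Given $A$ and the other three indices, the average over $k_2$ is $O_\prec(M^{-3})$ by unitarity. Hence $\EE\tr Q^4\prec M^{-5/2}$.

Put $\omega=\tr Q^2=\EE_{k,l}H_{kl}^2\prec1/M$. For $p\ge2$, expanding the square gives
\[
\|T_p\|^2=\EE_{k,l}H_{kl}^{2p}-2(2p-1)!!\;\EE_k\langle a_k,Qa_k\rangle^p+(2p-1)!!\;\EE_g\langle g,Qg\rangle^p .
\]
The middle average is at least $\omega^p$ by Jensen's inequality. The last one is $\omega^p+O(\omega^{p-2}\tr Q^4)$ by Wick's theorem. Thus
\[
\|T_p\|^2\le\EE_{k,l}H_{kl}^{2p}-(2p-1)!!\,\omega^p+C\omega^{p-2}\tr Q^4 .
\]
Since $\EE\omega^p\ge(\EE\omega)^p$, the lemma follows from \eqref{eq:H} for the orders $p$ and $1$. Finally, $T_1=0$.
\end{proof}

Now choose a subset $I\subset J$ of size $m$, independently of the phases, and let $\Psi$ refer to $I$. After closing $J\setminus I$, the incoming amplitudes on $J$ are $\Phi a_I$ for some $M\times m$ matrix $\Phi$.

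\begin{lemma}\label{lem:iso}
Let $u$ be a row vector on $J$ which is independent of the inner phases, given $I$, $J$ and the outer phases. With overwhelming probability all entries of $u\Phi$ are at most $2\|u\|$ in modulus.
\end{lemma}

\begin{proof}
Let $\|u\|=1$, and close $J\setminus I$ in random order, with $n_i$ as before. The row $u\Phi$ results from the steps $u'_x=u_x+cu_jS_{jx}$, where $S$ is the current matrix. By \eqref{eq:flux},
\[
\|u'\|^2=\|u\|^2+2\re\,[cu_j(Su^*)_j].
\]
So $u_x$ and $\|u\|^2$ are martingales. Stop when $\|u\|_\infty>2$, or $\|u\|^2>\ell^5$, or an entry of $S$ exceeds $\Lambda=\ell^{-13/2}$. The last case is excluded by \eqref{eq:reduced}.

The increments of $u_x$ are $O(\Lambda)$, with conditional variances $O(\Lambda^2\ell^5/n_i)$. Those of $\|u\|^2$ are $O(\ell^{5/2})$, with conditional variances $O(\ell^5/n_i)$. By \eqref{eq:Freedman} these martingales move by $o(1)$ and $o(\ell^5)$ respectively, so the process is not stopped.
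\end{proof}

The matrix $\psi=(1-U_{cc})^{-1}Z_c^{1/2}S_{cJ}$, with $c$ the complement of $J$, satisfies $\psi\psi^\dagger=H$. Its rows are therefore $a_k^TO$, where $O$ is unitary and does not depend on the inner phases. Closing the bonds in two stages shows that
\[
\Psi_k=a_k^TW\quad(k\notin J),\qquad W=O\Phi Z_I^{1/2}.
\]

\begin{lemma}\label{lem:gauss}
Fix $p$. With probability tending to one, all mixed moments of order $2p$ of the entries of $\Psi_k$ and $\Psi_k^*$ under $\EE_k$ are within $M^{-1/5}$ of the corresponding moments of $g^TW$.
\end{lemma}

\begin{proof}
Each difference of moments is a contraction $T_p\cdot\Theta$, where $\Theta$ is a tensor product of $2p$ columns of $W$ or $W^*$. Let a prime denote a second copy with independent inner phases.

Let $\Omega$ be the event that all entries of $\Phi$ are at most $2$. It has overwhelming probability by Lemma \ref{lem:iso}. On $\Omega\cap\Omega'$ the columns of $\Phi$ and $\Phi'$ have norm at most $2\sqrt M$. Applying Lemma \ref{lem:iso} with $u=(\Phi'e_x)^\dagger$ gives $|\langle We_x,W'e_x\rangle|\le4\sqrt M$ with overwhelming probability. Hence
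\[
\EE\,1_{\Omega\cap\Omega'}|\langle\Theta,\Theta'\rangle|\le CM^p .
\]
Choose a phase $\zeta$ with $\zeta\,T_p\cdot\Theta=|T_p\cdot\Theta|$. The tensor $T_p$ does not depend on the inner phases, so their average $\EE_{\rm in}$ satisfies
\[
\EE_{\rm in}1_\Omega|T_p\cdot\Theta|=T_p\cdot\EE_{\rm in}[1_\Omega\zeta\Theta]\le\|T_p\|\,\big(\EE_{\rm in}1_{\Omega\cap\Omega'}|\langle\Theta,\Theta'\rangle|\big)^{1/2}.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:tensor}, the full expectation is $O_\prec(M^{-1/4})$. There are at most $(2m)^{2p}\prec1$ moments, so Markov's inequality completes the proof.
\end{proof}

\subsection{Identification of the circular ensemble}

We can now prove Proposition \ref{prop:flat}. Fix $\nu$. Let $k_1,\dots,k_\nu$ be independent and uniform outside $J$, and let $\eta_i$ be independent random signs. With probability tending to one the $k_i$ are distinct, and we call their set $A$. For independent copies $g_i$ of $g$ define the $\nu\times\nu$ matrices
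\[
X_{ij}=\eta_i\eta_j\Psi_{k_i}G_{II}\Psi_{k_j}^\dagger,\qquad Y_{ij}=g_i^TWG_{II}W^\dagger g_j .
\]
Both are real symmetric, because $g_i$ lies in the real span of the $a_k$. The signs do not change the law of $G_{AA}$. By \eqref{eq:decomp} and \eqref{eq:Fsmall}, $X$ is thus within $o(1)$ of a matrix with that law.

Condition on $I$, $J$ and all phases. By \eqref{eq:Wegner} we have $\|G_{II}\|\prec1$ with probability tending to one. Odd moments of $\eta\Psi_k$ vanish. So Lemma \ref{lem:gauss} shows that each fixed conditional moment of $X$ differs from that of $Y$ by $o(1)$ in probability.

Write $Y_{11}$ as a quadratic form in standard Gaussians with matrix $Y_0$. Its second moment is $\varsigma^2=(\tr Y_0)^2+2\tr Y_0^2$, and all moments of $Y$ are bounded in terms of $\varsigma$. In particular, the fourth moment of $Y_{11}$ is at most $C\varsigma^4$. If $\varsigma\ge1$, the Paley--Zygmund inequality gives $|X_{11}|\ge\varsigma/2$ with conditional probability bounded away from zero. But $G_{kk}$ has the standard Cauchy law, since $U^{\{k\}}$ is uniform on the circle. Therefore $\varsigma$ is tight, and so are all conditional moments of $X$.

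For bounded $\varsigma$ the laws of $Y$ have uniformly exponential tails, so their limit points are determined by their moments. By compactness, the Prokhorov distance between the conditional laws of $X$ and $Y$ tends to zero in probability.

The law of $Y$ is invariant under orthogonal conjugation. Every limit point of the law of $U^A$ is thus invariant under $U\mapsto VUV^T$ for real orthogonal $V$. It is also invariant for diagonal unitary $V$, because $S^A$ is independent of the phases in $A$. These two groups generate the unitary group. Hence \emph{$U^A$ converges in law to the COE of size $\nu$}.

It remains to compare the eigenvalues of $G_{AA}/\nu$ and $G/n$. Let
\[
X_0=(n-M)^{-1}\big(\Psi_kG_{II}\Psi_l^\dagger\big)_{k,l\notin J}.
\]
By \eqref{eq:Fsmall} we have $\|F\|/n\to0$. Deleting the rows and columns in $J$ costs $O_\prec(\sqrt{M/n})$. So $\dist(G/n,X_0)\to0$ in probability.

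For $r\ge2$ and distinct indices, the conditional mean of $X_{i_1i_2}\cdots X_{i_ri_1}$ is $\tr X_0^r$. Products over disjoint index sets are conditionally independent. The conditional mean square of $\tr(X/\nu)^r-\tr X_0^r$ is therefore at most $C_r/\nu$ times the largest $2r$-th moment of an entry of $X$. This moment is tight and does not depend on $\nu$. Likewise $\tr X_0^2$ is tight.

Eigenvalue lists with a bounded sum of squares form a compact set for $\dist$. On this set the power sums of order $r\ge3$ are continuous and separate points. It follows that for every $\lambda>0$
\[
\lim_{\nu\to\infty}\limsup_{n\to\infty}\mathbb P\big(\dist(G/n,G_{AA}/\nu)>\lambda\big)=0 .
\]
The Cayley transform of the COE, divided by $\nu$, has the universal limit, and so has $G/n$. \qed

\section{Reduction of a general star graph to a flat one}
\label{sec:reduction}

We return to the graphs of Theorem \ref{thm:main}. With strong backscattering, only bonds close to resonance take part in a given eigenfunction. We will sample these bonds and match them. Put
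\[
\ell=\ln B,\qquad m=\lceil\ell^{20}\rceil,\qquad n=\lceil\ell^{100}\rceil,
\]
so that $\varepsilon=O(n^{-3})$. By \eqref{eq:tmin} we have $w_x/t_x\le C\varepsilon$.

Match all bonds, and denote the resulting matrices by $\hat S$, $\hat U$ and $\hat G$. The reduced matrix $\hat S^A$ can equally be obtained by matching only the bonds in $A$ and closing the others with the original phases. Define the weights
\[
\mu_x=w_xP_x(\phi_x)/\mathcal Z,\qquad\mathcal Z=\sum_xw_xP_x(\phi_x).
\]
The kernel $P_x$ has mean $1$ and mean square at most $2/t_x$. Thus $\mathcal Z$ has mean $1$ and variance $O(\varepsilon)$, and $\mathcal Z^n\to1$ in probability. Also $\mu_x\le C\varepsilon/\mathcal Z$.

\subsection{The secular equation in matched form}

Let $s$ be bounded. By \eqref{eq:Poisson}, the shift in \eqref{eq:Xi} multiplies $\hat z_x$ by $e^{2i\vartheta_x(s)}$, where $\vartheta_x$ is increasing and
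\[
\tan\vartheta_x(s)=\pi s\,\mathcal Z\mu_x\,(1+O(\varepsilon)).
\]
With the diagonal matrix $D(s)=\tan\vartheta(s)$ we have
\[
(1-iD)(1-e^{2i\vartheta}\hat U)=(1-D\hat G)(1-\hat U).
\]
So $s\ne0$ belongs to $\Xi$ with multiplicity equal to the nullity of $\hat G-D(s)^{-1}$.

For $s>0$ the eigenvalues of this matrix increase strictly from $-\infty$. The number of points of $\Xi$ in $(0,s]$ is therefore the number of its non-negative eigenvalues. By the min-max principle, it lies between the numbers of eigenvalues of $\mu^{1/2}\hat G\mu^{1/2}$ which are at least $(1\pm C\varepsilon)/(\pi s\mathcal Z)$. Negative $s$ are treated in the same way. The graphs are thus universal once we show that $\mu^{1/2}\hat G\mu^{1/2}$ has the universal limit.

\subsection{Sampling the resonant bonds}

Given the phases, draw $\nu\le n$ bonds independently from $\mu$. They are distinct with probability tending to one. On distinct samples the joint density of phases and bonds is
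\[
\mathcal Z^{-\nu}\prod_iw_{k_i}P_{k_i}(\phi_{k_i}).
\]
Since $\mathcal Z^{-\nu}\to1$, this law is within $o(1)$ in total variation of the following one. First the bonds are drawn from $w$. Then their phases are drawn with the densities $P_x/2\pi$, and all other phases are uniform. In this second law the $\hat z_x$ on the sample and the $z_x$ off the sample are independent and uniform.

Take two such samples $I$ and $A$, of sizes $m$ and $n$, which are independent given the phases. They are disjoint with probability tending to one. The matrix $S$ is $(4\varepsilon,0)$-regular. By Lemma \ref{lem:match}, matching any set of between $m$ and $n$ bonds produces a matrix to which Proposition \ref{prop:close} applies with this set. We use this twice.

\emph{The large sample.} As $\ell^6n^{-1/2}\le n^{-1/3}$, the matrix $\hat S^A$ is flat with probability tending to one. In the second law it is independent of the uniform phases $\hat z_x$, $x\in A$. By Proposition \ref{prop:flat}, $\hat G_{AA}/n$ has the universal limit.

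\emph{The small sample.} We apply Proposition \ref{prop:close} to all sets $I\cup\{k,l\}$ and take a union bound. Consider the decomposition \eqref{eq:decomp} of $\hat G$. With probability tending to one, \eqref{eq:Fsmall} holds with $\Lambda=\ell^{-13/2}$, and $\|\hat G_{II}\|\le m\ell$ by \eqref{eq:Wegner}. Since $\mu(I)\to0$, both $\mu^{1/2}F\mu^{1/2}$ and $F_{AA}/n$ tend to zero in Hilbert--Schmidt norm.

Up to $o(1)$ in $\dist$, the matrices $\mu^{1/2}\hat G\mu^{1/2}$ and $\hat G_{AA}/n$ therefore have the same eigenvalues as $Q_\mu^{1/2}\hat G_{II}Q_\mu^{1/2}$ and $Q_A^{1/2}\hat G_{II}Q_A^{1/2}$, where
\[
Q_\mu=\sum_k\mu_k\Psi_k^\dagger\Psi_k,\qquad Q_A=\frac1n\sum_{k\in A}\Psi_k^\dagger\Psi_k .
\]
Given $I$ and the phases, $Q_A$ is an empirical mean with expectation $Q_\mu$, and $\EE\|Q_A-Q_\mu\|^2_{\rm HS}\le4/n$. With probability tending to one,
\[
\|Q_A^{1/2}-Q_\mu^{1/2}\|\le\|Q_A-Q_\mu\|^{1/2}\le\ell^{1/2}n^{-1/4}.
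\]
The two eigenvalue lists then differ by $O(m\ell^{3/2}n^{-1/4})=o(1)$. Hence $\mu^{1/2}\hat G\mu^{1/2}$ has the universal limit. This proves the first statement of Theorem \ref{thm:main}.

\section{On higher order correlation functions and the failure of universality}
\label{sec:higher}

To pass from convergence in law to correlation functions we need moment bounds. They hold for every $S$, by the argument of \cite{CGK}.

The eigenphases of $e^{2\pi isw}ZS$ increase with speed at most $2\pi C/B$. So the number of points of $\Xi$ in a unit interval is at most the number $\mathcal N$ of eigenphases of $ZS$ in an arc of length $2\pi C/B$. Write $\mathcal N=\sum_x\varrho_x$, where $\varrho_x$ is the mass of the arc under the spectral measure of $e_x$. The average of this measure over $z_x$ is uniform, since $\langle e_x,(ZS)^re_x\rangle$ averages to zero for $r\ne0$. Resampling $z_x$ changes $\mathcal N$ by at most one. Therefore
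\[
\EE\mathcal N^{p+1}=\sum_x\EE\varrho_x\mathcal N^p\le C\,\EE(\mathcal N+1)^p ,
\]
and all moments of $\mathcal N$ are bounded uniformly in $B$.

Convergence in law thus implies convergence of all correlation functions. It also implies convergence of $\EE\sum_if(s_i)h(s_{i+1}-s_i)$ for continuous $f$ and $h$ of compact support, where $s_i$ are the ordered points of $\Xi$. For $\int f=1$ this is the integral of $h$ against the level spacing distribution. The proof of Theorem \ref{thm:main} is complete.

We turn to Theorem \ref{thm:converse}. The obstruction comes from the repetitions of the shortest periodic orbits, as for the Neumann star graph \cite{KS}. Let $f\ne0$ be a real function whose transform $\hat f(\tau)=\int f(s)e^{2\pi is\tau}ds$ is smooth and has compact support. Consider the trace formula \cite{KS} for $\mathcal F=\sum_{s\in\Xi}f(s)$. If we average over all phases except $z_x$, only the orbits which stay on $x$ survive:
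\[
\EE[\mathcal F\mid z_x]=\hat f(0)+2w_x\re\sum_{r\ge1}(z_xS_{xx})^r\hat f(rw_x).
\]
After centring, these are orthogonal projections of $\mathcal F$ on mutually orthogonal subspaces. Hence
\[
\operatorname{Var}\mathcal F\ge2\sum_xw_x^2\sum_{r\ge1}(1-t_x)^r|\hat f(rw_x)|^2 .
\]
If the bonds with $t_x\le Cw_x$ carry at least the fraction $c_0$ of the length, the Riemann sums give
\[
\liminf_{B\to\infty}\operatorname{Var}\mathcal F\ge2c_0\int_0^\infty e^{-2C\tau}|\hat f(\tau)|^2d\tau .
\]
For the test function $f(s/R)$ this bound grows linearly in $R$. For $\Sine$ the variance is at most $2\int|\tau||\hat f(\tau)|^2d\tau$, whatever $R$ is. By stationarity and the moment bounds, universality would imply convergence of the variances. This contradiction proves Theorem \ref{thm:converse}.

We end with three remarks on what has not been shown.

\noindent\textit{i.} The power $300$ has not been optimised. The range in which $B\Delta_g$ diverges more slowly than a power of $\ln B$ remains undecided here.

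\noindent\textit{ii.} We do not claim that a gap alone is sufficient. Corollary \ref{cor:gap} compares the gap with the largest jump probability, and it reduces to Tanner's condition when $q$ is of order $1/B$.

\noindent\textit{iii.} Lemma \ref{lem:step} uses the symmetry of $S$ and the fact that each phase acts on a single channel. Broken time-reversal invariance and general topologies are not covered.

\appendix
\section{Some results from probability and random-matrix theory}
\label{app}

\textbf{Freedman's inequality} \cite{Tropp}. Let $X_i$ be martingale differences with values in the real symmetric $d\times d$ matrices. Suppose that $\|X_i\|\le R$ and $\|\sum_i\EE[X_i^2\mid\text{past}]\|\le V$. Then the norm of some partial sum exceeds $\lambda$ with probability at most $2d\exp[-\lambda^2/(2V+2R\lambda/3)]$. For $d\le N$ and $\ell=\ln N$ this gives, with overwhelming probability,
\begin{equation}
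\max_j\Big\|\sum_{i\le j}X_i\Big\|\le C\big(\ell\sqrt V+\ell^2R\big).
\label{eq:Freedman}
\end{equation}
Complex scalar martingales are treated through their real and imaginary parts.

\medskip\noindent
\textbf{The circular orthogonal ensemble} \cite{Mehta}. The COE is the only probability measure on symmetric unitary $\nu\times\nu$ matrices which is invariant under $U\mapsto VUV^T$ for all unitary $V$. Its eigenphases, multiplied by $\nu/2\pi$, converge in law to $\Sine$. This process is stationary and symmetric under reflection, and its form factor satisfies $K(\tau)\le2|\tau|$.

Every unitary $V$ is a product of real orthogonal and diagonal unitary matrices. Indeed, $V^TV=O^TD^2O$ with $O$ real orthogonal and $D$ diagonal unitary. Then $VO^TD^{-1}$ is both unitary and orthogonal, and hence real.

\end{document}
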